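\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbf{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\rO}{\mathrm{O}}

\title{The Kodaira problem for simple compact K\"ahler manifolds}
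\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A compact K\"ahler manifold is simple if it is not covered by proper subvarieties of positive dimension. In every even dimension at least $6$, we construct a simple compact K\"ahler manifold whose real cohomology algebra is not that of a projective manifold. The Kodaira problem therefore has a negative answer for simple manifolds. The examples are simply connected and satisfy $h^{2,0}=1$. Each of them is the blow-up of a hyperk\"ahler manifold along a connected submanifold. We also observe that a simple manifold of odd dimension with a good minimal model has an algebraic approximation.
\end{abstract}

\maketitle

\section{Introduction}

In the bimeromorphic classification of compact K\"ahler manifolds, the manifolds farthest from algebraic geometry are the \emph{simple} ones. These are the manifolds of dimension at least $2$ whose very general point lies on no proper subvariety of positive dimension. Together with algebraic varieties, they are the basic pieces of Fujiki's structure theory~\cite{FujikiC}. The Kodaira problem asks whether a compact K\"ahler manifold has an \emph{algebraic approximation}, that is, a deformation with projective members arbitrarily close to the central one. We study it for these basic pieces.

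\begin{prob}[Kodaira problem for simple manifolds]\label{prob-simple}
Does every simple compact K\"ahler manifold have an algebraic approximation? Does it at least have the homotopy type of a projective manifold?
\end{prob}

Algebraic approximations exist for all compact K\"ahler surfaces by K.~Kodaira~\cite{Kodaira} and for all compact K\"ahler threefolds by H.-Y.~Lin~\cite{Lin3}. In any dimension, they exist for $K$-trivial K\"ahler varieties with log terminal singularities~\cite{BGL}, and a recent preprint of C.~Hacon and P.~Wang treats all minimal K\"ahler varieties~\cite{HW}. These results do not settle Problem~\ref{prob-simple}, because a deformation of a minimal model need not lift to the other bimeromorphic models.

Without the simplicity assumption the answer is negative. C.~Voisin found compact K\"ahler manifolds which are not homotopy equivalent to projective ones in each dimension $\ge 4$, and simply connected ones in each even dimension $\ge 6$~\cite{Voisin1}. K.~Oguiso~\cite{Oguiso} used C.~McMullen's automorphisms of non-projective K3 surfaces~\cite{McMullen} to obtain simply connected manifolds without algebraic approximation in each dimension $\ge 4$. L.~Wang~\cite{Wang} then showed that simply connected examples with an obstruction in the rational cohomology ring exist in the same range. See~\cite{Voisin2,GS} for uniruled examples. All these constructions start from a product, in which the graph of an endomorphism can be blown up. None of the resulting manifolds is simple, and to our knowledge Problem~\ref{prob-simple} has remained open.

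Our main result answers both of its questions negatively.

\begin{thm}\label{thm-main}
For every $n \ge 3$, there exist a simple hyperk\"ahler manifold $M$ of $\mathrm{K3}^{[n]}$-type and a connected submanifold $C \subset M$ of dimension $n$ with the following property. If $X$ is the blow-up of $M$ along $C$, then the graded algebra $H^\bullet(X,\bR)$ is not isomorphic to the real cohomology algebra of any projective manifold.

In particular, $X$ is a simple compact K\"ahler manifold of dimension $2n$ which is neither homotopy equivalent nor deformation equivalent to a projective manifold.
\end{thm}

The manifold $X$ is simply connected, with $b_2(X) = 24$ and $h^{2,0}(X) = 1$. By Kodaira's projectivity criterion, this value of $h^{2,0}$ is the smallest possible for a counterexample to the Kodaira problem.

The parity of the dimension is explained by the following consequence of~\cite{BGL} and~\cite{Lin01}.

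\begin{pro}\label{pro-odd}
Let $X$ be a simple compact K\"ahler manifold of odd dimension. If $X$ has a good minimal model, then $X$ has an algebraic approximation.
\end{pro}

Good minimal models of compact K\"ahler manifolds are the subject of the recent preprint~\cite{HuLiu}. Granting their existence, Problem~\ref{prob-simple} is now decided in every dimension but one. We do not know the answer in the remaining case.

\begin{que}
Does every simple compact K\"ahler fourfold have an algebraic approximation?
\end{que}

The idea behind Theorem~\ref{thm-main} is that a simple manifold may still contain a subvariety which fibers over a product. We use a $20$-dimensional family of hyperk\"ahler manifolds containing a $\bP^{n-2}$-bundle over a product $S_1 \times S_2$ of K3 surfaces. The ambient manifold provides a rational Hodge isometry between $S_1$ and $S_2$. For special members of the family there is also an isomorphism between $S_1$ and $S_2$, and the two identifications differ by an isometry which is incompatible with projectivity. The submanifold $C$ is the part of the bundle lying over the graph of this isomorphism. Recording an endomorphism in cohomology by blowing up a graph is Voisin's idea~\cite{Voisin1}, and our isometries are rational analogues of those in~\cite{McMullen,Oguiso}.

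The family is constructed in Section~\ref{sec-family}. In Section~\ref{sec-simple} we prove that all its members of Picard number one are simple. A statement about very general members would not suffice, since the special members form a countable set. These special members are produced in Section~\ref{sec-periods}. Theorem~\ref{thm-main} and Proposition~\ref{pro-odd} are proved in Section~\ref{sec-concl}.

\section{Deformations of a projective bundle in a hyperk\"ahler manifold}\label{sec-family}

\subsection{Terminology}\label{ssec-term}

A \emph{subvariety} is an irreducible closed analytic subset. A property holds at a \emph{very general} point if it holds outside a countable union of proper subvarieties. Simplicity is defined for compact varieties as it is for manifolds, and it is invariant under bimeromorphic maps and finite covers.

A \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $M$ such that $H^0(M,\Omega^2_M)$ is spanned by a symplectic form. We use the basic facts in~\cite{Beauville,HuyHK}. The Beauville--Bogomolov form on $H^2(M,\bZ)$ is denoted by $q$, and we write $q(x) = q(x,x)$. If $M$ is of $\mathrm{K3}^{[n]}$-type with $n \ge 2$, then $q$ has signature $(3,20)$ and
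\begin{equation}\label{eq-Fujiki}
\int_M x^{2n} = c_n\, q(x)^n, \qquad c_n = \frac{(2n)!}{2^n\, n!}.
\end{equation}
For a rational quadratic space $V$, we set
$$\Omega_V := \left\{[\sigma] \in \bP(V_\bC) \mid q(\sigma) = 0,\ q(\sigma,\bar\sigma) > 0\right\}.$$

Throughout the article we fix $n \ge 3$ and put $r := n-1 \ge 2$.

\subsection{A moduli space of sheaves}

The subvariety in the next lemma is the locus of non-locally free sheaves in a moduli space. Loci of this kind are well known from the birational geometry of such spaces (see for instance~\cite{BM}).

\begin{lem}\label{lem-model}
There exist a projective hyperk\"ahler manifold $M_0$ of $\mathrm{K3}^{[n]}$-type, two K3 surfaces $S_1$ and $S_2$, and a submanifold $Z \subset M_0$ which is a $\bP^{r-1}$-bundle
$$\pi = (\pi_1,\pi_2) : Z \to B := S_1 \times S_2,$$
with the following properties. Let $\ell \in H_2(M_0,\bZ)$ be the class of a line in a fiber of $\pi$.
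\begin{enumerate}[i)]
\item The linear form defined by $\ell$ on $H^2(M_0,\bZ)$ is primitive. There is a primitive class $\lambda \in H^2(M_0,\bZ)$ such that $q(\lambda) = -2r$ and $q(\lambda,y) = 2\, y\cdot \ell$ for all $y$. In particular $\lambda \cdot \ell = -r$.
\item Let $V := \lambda^\perp \subset H^2(M_0,\bQ)$. There are isometries $\rho_i : V \xrightarrow{\sim} H^2(S_i,\bQ)$ such that
\begin{equation}\label{eq-restr}
y_{|Z} = \pi_1^*\rho_1(y) + \pi_2^*\rho_2(y) \quad \text{for all } y \in V.
\end{equation}
\item The normal bundle $N_{Z/M_0}$ is isomorphic to $\Omega_{Z/B}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S_1$ be a K3 surface with $\mathrm{Pic}(S_1) = \bZ h$, where $h$ is ample and $h^2 = 2r$. We endow $H^\bullet(S_1,\bZ)$ with the Mukai pairing
$$\langle (y_0,y_1,y_2),(y_0',y_1',y_2')\rangle = y_1y_1' - y_0y_2' - y_2y_0'$$
and consider the Mukai vectors
$$w := (r,h,1), \qquad p := (0,0,1), \qquad v := w - p = (r,h,0).$$
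They satisfy $w^2 = 0$ and $v^2 = 2r$. Since $h$ generates $\mathrm{Pic}(S_1)$, a semistable sheaf with Mukai vector $v$ or $w$ is slope stable. Let $M_0$ and $S_2$ be the moduli spaces of stable sheaves with Mukai vectors $v$ and $w$ respectively.

For a coherent sheaf $\cF$ on $S_1 \times T$, where $T$ is a projective manifold, let $\theta_\cF(y)$ be the component in $H^2(T,\bQ)$ of
$$\mathrm{pr}_{T*}\left(\mathrm{ch}(\cF) \cdot \mathrm{pr}_{S_1}^*\big(y^\vee \sqrt{\mathrm{td}_{S_1}}\big)\right), \qquad y^\vee := (y_0,-y_1,y_2).$$
By Mukai~\cite{Mukai}, $S_2$ is a K3 surface. It carries a universal sheaf $\cE$ because $\langle w,(1,0,0)\rangle = -1$, and $\theta_\cE$ induces an isometry $w^\perp/\bZ w \simeq H^2(S_2,\bZ)$. By O'Grady~\cite{OGrady}, $M_0$ is a projective hyperk\"ahler manifold of $\mathrm{K3}^{[n]}$-type, and there is a Hodge isometry $v^\perp \simeq H^2(M_0,\bZ)$ whose composition with the pullback by the classifying map of any family $\cF$ is $\theta_\cF$. We identify these two lattices.

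Every $E \in S_2$ is locally free. Indeed, if $E^{\vee\vee}/E$ has length $k$, then $E^{\vee\vee}$ is stable with Mukai vector $w + kp$. Thus $-2rk = (w+kp)^2 \ge -2$, and $k = 0$.

Let $\pi : Z \to S_1 \times S_2$ be the bundle of one-dimensional quotients of $\cE$. Let $\cQ$ be the pushforward of $\cO_Z(1)$ by the graph $Z \to S_1 \times Z$ of $\pi_1$, and let $\cF$ be the kernel of the tautological surjection $(\mathrm{Id} \times \pi_2)^*\cE \to \cQ$. This is a flat family of slope stable sheaves of the form $F = \ker(E \to \bC_x)$. It defines a morphism $j : Z \to M_0$.

The map $j$ is injective, because $F$ determines the inclusion $F \subset F^{\vee\vee} = E$ and $\mathrm{Aut}(E) = \bC^*$. A tangent vector to $Z$ gives a deformation $F_\varepsilon \subset E_\varepsilon$ of this inclusion over $\bC[\varepsilon]/(\varepsilon^2)$. Suppose that $F_\varepsilon$ is the trivial deformation. Then $E_\varepsilon$ is trivialized over $S_1 \setminus \{x\}$, and since $E_\varepsilon$ is locally free, this trivialization extends over $x$. The deformation of the inclusion is therefore trivial, and the tangent vector is zero. Hence $j$ is an embedding.

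Put $\zeta := c_1(\cO_Z(1))$. The Grothendieck--Riemann--Roch formula gives $\theta_\cQ(y) = y_0\zeta - \pi_1^*y_1$. Consequently
\begin{equation}\label{eq-GRR}
y_{|Z} = \pi_1^*y_1 + \pi_2^*\theta_\cE(y) - y_0\zeta \quad \text{for all } y \in v^\perp .
\end{equation}
In particular $y \cdot \ell = -y_0$. This linear form is primitive, as $(1,0,0) \in v^\perp$. The class $\lambda := w + p = (r,h,2)$ is primitive, lies in $v^\perp$, and has square $-2r$. For $y \in v^\perp$ we have $q(\lambda,y) = 2\langle p,y\rangle = -2y_0$. This proves i).

The space $V$ is the orthogonal complement of $w$ and $p$. It is non-degenerate of dimension $22$, so $\rho_1(y) := y_1$ and $\rho_2(y) := \theta_\cE(y)$ are bijective isometries. Now ii) follows from~\eqref{eq-GRR}.

The class of the symplectic form $\sigma$ of $M_0$ lies in $V_\bC$. By ii), $\sigma_{|Z}$ is the pullback of a $2$-form on $B$. Thus $\sigma$ induces a surjection $N_{Z/M_0} \to \Omega_{Z/B}$. Both bundles have rank $r-1$, which proves iii).
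\end{proof}

\subsection{Deformations of the pair}

Let $\cM \to \Def(M_0)$ be the Kuranishi family. Its base is smooth of dimension $21$, and we identify the cohomology of its fibers $M_t$ with that of $M_0$. Let $\Delta \subset \Def(M_0)$ be the locus where $\lambda$ is of type $(1,1)$. By the local Torelli theorem, $t \mapsto [\sigma_t]$ identifies $\Delta$ with an open subset of the $20$-dimensional manifold $\Omega_V$. Here $\sigma_t$ is the symplectic form of $M_t$. We take $\Delta$ to be a small ball.

The following is a case of the stability of coisotropic fibrations studied by C.~Lehn and G.~Pacienza~\cite{LP}. We include a proof.

\begin{lem}\label{lem-deform}
After shrinking $\Delta$, the submanifold $Z$ and the map $\pi$ deform over $\Delta$ to a smooth family of submanifolds $Z_t \subset M_t$ and of $\bP^{r-1}$-bundles
$$Z_t \to S_{1,t} \times S_{2,t},$$
where $S_{i,t}$ is a deformation of $S_i$. For each $t \in \Delta$, formula~\eqref{eq-restr} holds on $Z_t$, and $\rho_i : V \to H^2(S_{i,t},\bQ)$ is a Hodge isometry for the Hodge structure on $V$ given by $M_t$.
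\end{lem}

\begin{proof}
Let $F \simeq \bP^{r-1}$ be a fiber of $\pi$. By Lemma~\ref{lem-model}.iii) there is an exact sequence
$$0 \to \cO_F^{\oplus 4} \to N_{F/M_0} \to \Omega_F \to 0.$$
So $h^0(N_{F/M_0}) = 4$ and $h^1(N_{F/M_0}) = 1$. As $N_{F/\cM}/N_{F/M_0} \simeq \cO_F^{\oplus 21}$, we obtain
$$h^0(N_{F/\cM}) - h^1(N_{F/\cM}) = 24.$$
The reduced Douady space $\cD$ of $\cM$ thus has dimension at least $24$ at $[F]$.

A point of $\cD$ near $[F]$ is a projective space contained in some fiber $M_t$, and its lines have class $\ell$. Hence $\sigma_t \cdot \ell = 0$, which means that $t \in \Delta$. We obtain a holomorphic map from a neighborhood of $[F]$ in $\cD$ to $\Delta$. The kernel of its differential at $[F]$ is contained in $H^0(N_{F/M_0})$. So the Zariski tangent space of $\cD$ at $[F]$ has dimension at most $4 + 20$. It follows that, at $[F]$, the space $\cD$ is smooth of dimension $24$ and submersive over $\Delta$.

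This holds for every fiber $F$. The injective map $B \to \cD$ therefore identifies the compact fourfold $B$ with a connected component of the fiber over $0$. After shrinking $\Delta$, a neighborhood of $B$ in $\cD$ is smooth and proper over $\Delta$. Let $B_t$ be its fibers and let $Z_t \to B_t$ be the universal families. The maps $Z_t \to M_t$ are embeddings for small $t$, since this is the case for $t=0$.

We have $H^1(T_B) = H^1(T_{S_1}) \oplus H^1(T_{S_2})$, and K3 surfaces are unobstructed. Hence the Kuranishi family of $B$ is the product of those of the $S_i$, and $B_t = S_{1,t} \times S_{2,t}$. Formula~\eqref{eq-restr} is topological, so it persists. Finally, the pullback $H^2(B_t,\bQ) \to H^2(Z_t,\bQ)$ is an injective morphism of Hodge structures, so the $\rho_i$ are morphisms of Hodge structures.
\end{proof}

\section{Members of Picard number one}\label{sec-simple}

This section is devoted to the following statement.

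\begin{pro}\label{pro-simple}
Let $t \in \Delta$. If $\NS(M_t) = \bZ\lambda$, then $M_t$ is simple.
\end{pro}

We fix such a $t$. The class of a curve in $M_t$ is a Hodge class, so by Lemma~\ref{lem-model}.i) it is an integer multiple of $\ell$, modulo torsion. The multiple is positive, because $M_t$ is K\"ahler and $\ell$ is the class of a line in $Z_t$.

\subsection{Divisors}

The inequality $D \cdot R \ge -2$ in the next proof is familiar from the study of prime exceptional divisors~\cite{Markman}. We prove it directly, since $M_t$ is not projective.

\begin{lem}\label{lem-div}
If $n \ge 4$, then $M_t$ contains no divisor. If $n = 3$, then $Z_t$ is the only prime divisor of $M_t$, and its class is $\lambda$.
\end{lem}

\begin{proof}
Let $D \subset M_t$ be a prime divisor, of class $m\lambda$. For a K\"ahler class $\omega$, both $q(D,\omega)$ and $q(\lambda,\omega) = 2\,\omega\cdot\ell$ are positive. So $m > 0$ and $q(D) < 0$. By Boucksom~\cite[\S4]{BoucksomZar}, a prime divisor of negative square in a hyperk\"ahler manifold is uniruled.

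Let $\widetilde D \to D$ be a K\"ahler resolution, and let $\gamma : \bP^1 \to \widetilde D$ be a general member of a covering family of rational curves. Its image $R \subset D$ meets the smooth locus of $D$. Since $\gamma^*T_{\widetilde D}$ is nef, every map $T_{\bP^1} \to \gamma^*\Omega_{\widetilde D}$ is zero. This applies to the contraction with the pullback of $\sigma_t$. Hence at its general point, $R$ is tangent to the one-dimensional kernel of $\sigma_{t|D}$.

For a local equation $g$ of $D$, let $\xi_g$ be the vector field defined by $\sigma_t(\xi_g,\cdot) = dg$. It spans that kernel at the smooth points of $D$, and $\xi_{ag} = a\xi_g$ along $D$ for every unit $a$. The field $\xi_g$ is thus tangent to the reduced curve $R$, and by Seidenberg's theorem it lifts to the normalization $\nu : \bP^1 \to R$. These lifts define a non-zero map $\nu^*\cO(-D) \to T_{\bP^1}$. Therefore $D \cdot R \ge -2$.

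On the other hand, $[R] = k\ell$ with $k \ge 1$, so $D \cdot R = -mkr$. We conclude that $r = 2$ and $m = 1$. When $r = 2$, the submanifold $Z_t$ is a prime divisor. It is the only one, because two distinct prime divisors $D$ and $D'$ always satisfy $q(D,D') \ge 0$, whereas $q(\lambda) < 0$.
\end{proof}

\begin{lem}\label{lem-pi1}
If $n = 3$, then $M_t \setminus Z_t$ is simply connected.
\end{lem}

\begin{proof}
The pairs $(M_s,Z_s)$ for $s \in \Delta$ are all diffeomorphic, so we may work with any one of them. We first choose a suitable projective member.

Let $\omega_0 \in V_\bR$ be a $(1,1)$-class in the positive cone of $M_t$ with $q(\omega_0) = 1$, and put $\omega := \omega_0 - \frac25\lambda$. Since $q(\lambda) = -4$, we have $q(\omega) = \frac{9}{25}$ and $q(\omega,\lambda) = \frac85$. In particular
\begin{equation}\label{eq-ineq}
0 < q(\omega) < q(\omega,\lambda)^2.
\end{equation}
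The class $\omega$ lies in the positive cone and is positive on every curve. By the Huybrechts--Boucksom criterion~\cite{BoucksomCone}, it is K\"ahler.

Let $\omega'$ be a rational class close to $\omega$, and let $\omega_0'$ be its component in $V$. Choose $g \in \rO(V_\bR)$ close to the identity which sends $\omega_0$ to a multiple of $\omega_0'$. Then $[g\sigma_t]$ is the period of some $s \in \Delta$ close to $t$, and $\omega'$ is of type $(1,1)$ on $M_s$. Being a K\"ahler class is an open condition in families. So $\omega'$ is an ample $\bQ$-class on $M_s$, and it still satisfies~\eqref{eq-ineq}. From~\eqref{eq-Fujiki} we get
$$\int_{M_s} \lambda^2\omega'^4 = 3q(\lambda)q(\omega')^2 + 12\,q(\omega')q(\omega',\lambda)^2 = 12\,q(\omega')\left(q(\omega',\lambda)^2 - q(\omega')\right) > 0.$$

Let $A \subset M_s$ be the surface cut out by four general members of a very ample multiple of $\omega'$. It is simply connected, and $R := A \cap Z_s$ is a smooth connected curve with $R^2 > 0$ on $A$. By the Lefschetz theorem for quasi-projective varieties~\cite{HammLe}, the map $\pi_1(A \setminus R) \to \pi_1(M_s \setminus Z_s)$ is surjective. For a smooth connected curve $R$ of positive self-intersection on a smooth projective surface $A$, Nori's theorem~\cite[Proposition 3.27]{Nori} says that the kernel of $\pi_1(A\setminus R) \to \pi_1(A)$ is abelian. Hence $\pi_1(M_s \setminus Z_s)$ is abelian.

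Finally, $H_1(M_s \setminus Z_s,\bZ)$ is the cokernel of the map $H_2(M_s,\bZ) \to \bZ$ given by the intersection with $Z_s$. It vanishes because $[Z_s] = \lambda$ is primitive.
\end{proof}

\subsection{Covering families}

When there is no divisor at all, the following criterion is due to F.~Campana, K.~Oguiso, and T.~Peternell~\cite{COP}.

\begin{lem}\label{lem-crit}
Let $M$ be a hyperk\"ahler manifold with only finitely many prime divisors. If the complement of their union is simply connected, then $M$ is simple.
\end{lem}

\begin{proof}
The finiteness assumption implies that meromorphic functions on $M$ are constant. Suppose that $M$ is not simple. The cycle space of $M$ has countably many irreducible components, and they are compact~\cite{FujikiDouady}. So there is a component $T$ whose general member is a subvariety of dimension $d$, with $0 < d < \dim M$, and whose universal cycle $\cC \subset T \times M$ surjects onto $M$. Choose $T$ with $d$ maximal. Then $d \le \dim M - 2$.

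We claim that $\cC \to M$ is generically finite. By Campana's algebraicity theorem~\cite{Campana}, the components of a general fiber of this map are Moishezon. Suppose that they have positive dimension. Then a general point $(\tau,x)$ of $\cC$ lies on a compact curve contained in the fiber over $x$. The cycles parameterized by this curve sweep out a subvariety of dimension $d+1$ through $x$. Since $d + 1 < \dim M$, this contradicts the maximality of $d$.

Let $M' \to M$ be the finite part of the Stein factorization of the map from the normalization of $\cC$ to $M$. By purity of the branch locus, it is \'etale over the complement of the divisors of $M$. This complement is simply connected and $M'$ is irreducible, so the degree is one.

We obtain a dominant meromorphic map $M \dashrightarrow T$ with $0 < \dim T < \dim M$. In particular $T$ is in Fujiki's class, and so is bimeromorphic to a compact K\"ahler manifold $T'$. As $T'$ has no non-constant meromorphic function, Kodaira's criterion provides a non-zero holomorphic $2$-form on it. Its pullback to $M$ is a non-zero degenerate holomorphic $2$-form, which is impossible.
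\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro-simple}]
By Lemmas~\ref{lem-div} and~\ref{lem-pi1}, the manifold $M_t$ satisfies the hypotheses of Lemma~\ref{lem-crit}.
\end{proof}

\section{Members for which the two K3 surfaces are isomorphic}\label{sec-periods}

The space $V$ has signature $(3,19)$ and contains the two even unimodular lattices
$$L_i := \rho_i^{-1}\big(H^2(S_i,\bZ)\big), \qquad i = 1,2.$$
We look for periods at which they become Hodge isometric.

\begin{pro}\label{pro-isom}
Let $U \subset \Omega_V$ be a non-empty open subset. There exists $\varphi \in \rO(V)$ with $\varphi(L_1) = L_2$ which satisfies the following conditions.
\begin{enumerate}[i)]
\item The characteristic polynomial of $\varphi$ is irreducible over $\bQ$.
\item Some eigenvector $\sigma$ of $\varphi$ satisfies $[\sigma] \in U$.
\item The space $V_\bR$ is the orthogonal sum of eleven planes, which are the eigenspaces of $\varphi + \varphi^{-1}$. One plane $\Pi$ is indefinite, one plane $P$ is positive definite, and the others are negative definite. The eigenvalue on $P$ lies between the eigenvalues on two of the negative definite planes.
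\end{enumerate}
\end{pro}

We obtain i) from congruences, in the manner of G.~Prasad and A.~Rapinchuk~\cite{PrasadRap}. We obtain ii) and iii) from mixing and a closing argument, as is customary in homogeneous dynamics. Let $G$ be the identity component of $\rO(V_\bR)$, and let $\Gamma := \rO(L_1) \cap G$.

\subsection{Irreducibility}

\begin{lem}\label{lem-coset}
There exist $\psi \in \rO(V) \cap G$ with $\psi(L_1) = L_2$ and a subgroup $\Gamma' \subset \Gamma$ of finite index such that every element of $\psi\Gamma'$ has irreducible characteristic polynomial.
\end{lem}

\begin{proof}
The lattices $L_1$ and $L_2$ are isometric, so there is $\psi_0 \in \rO(V)$ with $\psi_0(L_1) = L_2$. Composing with reflections in vectors of $L_1$ of square $\pm 2$, we may assume that $\psi_0 \in G$.

Choose two distinct primes $p_1,p_2 \ge 5$ such that $\psi_0$ preserves $L_1 \otimes \bZ_{p_i}$ and the spinor norm of $\psi_0$ is a square in $\bQ_{p_i}$. Let $\Theta_i \subset \SO(L_1/p_iL_1)$ be the kernel of the spinor norm. The reduction of $\psi_0$ modulo $p_i$ lies in $\Theta_i$.

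For a prime $p \ge 5$ and $k \ge 1$, endow $\bF_{p^{2k}}$ with the quadratic form $x \mapsto \mathrm{Tr}_{\bF_{p^k}/\bF_p}(x^{p^k+1})$. This is the non-split quadratic space of dimension $2k$ over $\bF_p$. The cyclic group $\{z \mid z^{p^k+1} = 1\}$ acts on it by multiplication, through isometries of determinant one. The square of a generator has trivial spinor norm. It has order $(p^k+1)/2$, so it lies in no proper subfield of $\bF_{p^{2k}}$, and its characteristic polynomial is irreducible.

The quadratic space $L_1/p_iL_1$ has dimension $22$ and determinant $-1$, so it is split. It is therefore the sum of the non-split spaces of dimensions $2i$ and $22-2i$. Hence $\Theta_i$ contains an element $g_i$ whose characteristic polynomial is the product of two irreducible factors, of degrees $2i$ and $22 - 2i$.

By strong approximation for the spin group of $V$~\cite[Theorem 7.12]{PlatRap}, the image of $\Gamma$ under reduction modulo $p_1p_2$ contains $\Theta_1 \times \Theta_2$. So some $\psi \in \psi_0\Gamma$ reduces to $(g_1,g_2)$. Let $\Gamma'$ be the kernel of the reduction. A proper monic rational factor of the characteristic polynomial of an element of $\psi\Gamma'$ would have degree both in $\{2,20\}$ and in $\{4,18\}$. Hence there is no such factor.
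\end{proof}

\subsection{The position of the eigenvectors}

\begin{proof}[Proof of Proposition~\ref{pro-isom}]
Pick $[\sigma_0] \in U$, and let $P_0$ be the positive plane spanned by the real and imaginary parts of $\sigma_0$. Choose an orthogonal decomposition
$$V_\bR = \Pi_0 \oplus P_0 \oplus N_1 \oplus \dots \oplus N_9,$$
where $\Pi_0$ is spanned by two isotropic vectors $e_+$ and $e_-$, and the $N_i$ are negative definite planes. Let $m$ be an isometry of $\Pi_0^\perp$ which rotates $P_0,N_1,\dots,N_9$ by ten distinct angles in $(0,\pi)$. We require the angle on $P_0$ to be neither the smallest nor the largest. Note that $\sigma_0$ is an eigenvector of $m$. For $s > 1$, define $g_s \in G$ by
$$g_s(e_\pm) = s^{\pm1}e_\pm, \qquad g_{s|\Pi_0^\perp} = m.$$

Let $\psi$ and $\Gamma'$ be as in Lemma~\ref{lem-coset}. The group $G$ is a connected non-compact simple Lie group with finite center, and $\Gamma'$ is a lattice in $G$ by the theorem of Borel and Harish-Chandra. By the Howe--Moore theorem~\cite{HoweMoore}, the action of $G$ on $G/\Gamma'$ is mixing. Thus for every open neighborhood $O$ of $1 \in G$ and all sufficiently large $s$, the sets $g_sO\Gamma'$ and $O^{-1}\psi\Gamma'$ meet. This gives a sequence
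$$\varphi_j = k_j\, g_{s_j}\, k_j' \in \psi\Gamma', \qquad k_j \to 1, \quad k_j' \to 1, \quad s_j \to \infty.$$
Each $\varphi_j$ maps $L_1$ onto $L_2$ and satisfies i). We check ii) and iii) for large $j$.

The operators $s_j^{-1}\varphi_j$ and $s_j^{-1}\varphi_j^{-1}$ converge to projectors of rank one, with images $\bR e_+$ and $\bR e_-$ respectively. So $\varphi_j$ has real eigenvectors converging to $e_+$ and $e_-$, with eigenvalues tending to $\infty$ and $0$. They span a $\varphi_j$-invariant plane $\Pi_j$ which converges to $\Pi_0$.

Choose $h_j \in G$ with $h_j \to 1$ and $h_j(\Pi_0) = \Pi_j$. Then
$$\varphi_j' := h_j^{-1}\varphi_jh_j = \kappa_j\, g_{s_j}\, \kappa_j', \qquad \kappa_j \to 1,\quad \kappa_j' \to 1,$$
and $\varphi_j'$ preserves $\Pi_0^\perp$. Let $\mathrm{pr}$ be the orthogonal projection onto $\Pi_0^\perp$. Since $\mathrm{pr} \circ g_s = m \circ \mathrm{pr}$, we have
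$$(\mathrm{pr} \circ \kappa_j^{-1})_{|\Pi_0^\perp} \circ \varphi'_{j|\Pi_0^\perp} = m \circ (\mathrm{pr}\circ \kappa_j')_{|\Pi_0^\perp}.$$
It follows that $\varphi'_{j|\Pi_0^\perp}$ converges to $m$.

The twenty eigenvalues of $m$ are distinct and non-real, and each eigenvector $z$ of $m$ satisfies $q(z,\bar z) \ne 0$. For large $j$, the eigenvalues and eigenlines of $\varphi_j$ on $\Pi_j^\perp$ are close to those of $m$. In particular $q(z,\bar z)$ is non-zero on these eigenlines, with unchanged sign. The eigenvalues therefore have modulus one, and the eigenlines are isotropic. So $\varphi_j$ rotates ten definite planes close to $P_0,N_1,\dots,N_9$, by angles close to those of $m$. This proves ii) and iii).
\end{proof}

\section{Algebraic approximations of simple manifolds}\label{sec-concl}

\subsection{The manifold $X$}

We apply Proposition~\ref{pro-isom} to $U = \Delta$. It gives an isometry $\varphi$ and a point $t \in \Delta$ such that $\sigma_t$ is an eigenvector of $\varphi$. From now on we write $M := M_t$.

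The Hodge classes of $V$ form a proper $\varphi$-invariant rational subspace, so they are all zero by Proposition~\ref{pro-isom}.i). Thus $\NS(M) = \bZ\lambda$, and $M$ is simple by Proposition~\ref{pro-simple}. By Lemma~\ref{lem-deform}, the surfaces $S_{1,t}$ and $S_{2,t}$ have Picard number zero, so their K\"ahler cones are their positive cones. Moreover
$$\rho_2\,\varphi\,\rho_1^{-1} : H^2(S_{1,t},\bZ) \to H^2(S_{2,t},\bZ)$$
is a Hodge isometry. Replacing $\varphi$ by $-\varphi$ does not affect the conclusions of Proposition~\ref{pro-isom}, so we may assume that this isometry preserves the positive cones. By the global Torelli theorem~\cite[Chapter 7]{HuyK3}, it equals $f^*$ for an isomorphism $f : S_{2,t} \to S_{1,t}$.

Let $\Sigma \subset S_{1,t}\times S_{2,t}$ be the graph of $f$, and let $C \subset Z_t$ be its preimage. Then $C$ is a $\bP^{n-2}$-bundle over $\Sigma$, of dimension $n$. We define $X$ to be the blow-up of $M$ along $C$. It is a simple compact K\"ahler manifold. If $e$ is the class of the exceptional divisor, then
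$$H^2(X,\bQ) = V \oplus \bQ\lambda \oplus \bQ e.$$

Put $u := 2 + \varphi + \varphi^{-1}$. This is a self-adjoint endomorphism of $V$, whose eigenspaces $V_1,\dots,V_{11} \subset V_\bR$ are the planes of Proposition~\ref{pro-isom}.iii). The algebra $K := \bQ[u]$ is a subfield of $\bQ[\varphi]$, of degree $11$. In particular $u$ is invertible.

We shall only use the cohomology algebra of $X$ through the polynomial
$$\Phi(x) := \int_X x^{2n}, \qquad x \in H^2(X,\bC).$$

\begin{lem}\label{lem-form}
There are homogeneous polynomials $g_1$ and $g_2$, of degrees $n-2$ and $n$, such that $g_1(1,0) \ne 0$ and
\begin{equation}\label{eq-form}
\Phi(y + a\lambda + be) = c_n\left(q(y) - 2ra^2\right)^n + b^n\big(g_1(a,b)\,q(y,uy) + g_2(a,b)\big)
\end{equation}
for all $y \in V_\bC$ and $a,b \in \bC$.
\end{lem}

\begin{proof}
Since $C$ has codimension $n$, for $x \in H^2(M,\bC)$ we have
$$\Phi(x + be) = \int_M x^{2n} + \sum_{j=n}^{2n} \binom{2n}{j}\, b^j \int_C x^{2n-j}\beta_j .$$
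Here $\beta_j \in H^{2(j-n)}(C,\bZ)$ is, up to sign, a Segre class of $N_{C/M}$, and $\beta_n = (-1)^{n-1}$. The first term is given by~\eqref{eq-Fujiki}. We substitute $x = y + a\lambda$ in the other terms and expand in powers of $y$.

By~\eqref{eq-restr}, the class $y_{|C}$ is the pullback of the class
$$f^*\rho_1(y) + \rho_2(y) = \rho_2\big((1+\varphi)y\big)$$
on $\Sigma \simeq S_{2,t}$. So $y^3_{|C} = 0$, and $y^2_{|C}$ is the class of a fiber of $C \to \Sigma$ multiplied by
$$q\big((1+\varphi)y\big) = q(y,uy).$$

The terms which are linear in $y$ are combinations of the rational linear forms $y \mapsto \int_C y\,\lambda^{2n-j-1}\beta_j$. These forms vanish on $\sigma_t$ for reasons of type. As $V$ has no non-zero Hodge class, they are zero. This proves~\eqref{eq-form}.

Finally, $g_1(1,0)$ is a non-zero multiple of the degree of $\lambda^{n-2}$ on a fiber of $C \to \Sigma$. This degree is $(-r)^{n-2} \ne 0$.
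\end{proof}

\subsection{Symmetries of the intersection form}

The next lemma is in the spirit of an argument of P.~Deligne~\cite[Lemma 2]{Voisin1}: a connected group which preserves an algebraic set preserves each of its irreducible components.

\begin{lem}\label{lem-group}
Let $\mathbf{T}$ be the identity component of the stabilizer of $\Phi$ in $\mathrm{GL}(H^2(X,\bC))$. Then
$$\mathbf{T} = \prod_{i=1}^{11} \SO(V_{i,\bC}),$$
where the right-hand side acts trivially on $\lambda$ and $e$.
\end{lem}

\begin{proof}
The product preserves $\Phi$ by~\eqref{eq-form}. For the reverse inclusion, write
$$\Phi = c_nQ^n + b^nR, \qquad Q := q(y) - 2ra^2.$$
Let $H := H^2(M,\bC)$, which is the hyperplane $b = 0$. We have
$$R_{|H} = a^{n-2}\big(g_1(1,0)\,q(y,uy) + g_2(1,0)\,a^2\big).$$
The irreducible quadratic form $Q$ does not divide $R_{|H}$, because $u$ is not a scalar. Near a general point of the cone $\{b = Q = 0\}$, the functions $z_1 := c_n^{1/n}Q$ and $z_2 := bR^{1/n}$ are therefore part of a system of coordinates, in which $\Phi = z_1^n + z_2^n$. So this cone is an irreducible component of the critical locus of $\Phi$. Hence $\mathbf{T}$ preserves the cone and its linear span $H$. Since $\Phi_{|H} = c_nQ^n$ and $\mathbf{T}$ is connected, $\mathbf{T}$ acts on $H$ by isometries.

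The line $\bC e$ is the set of vectors $z$ such that the derivative of $\Phi$ in the direction $z$ vanishes on $H$. So $\mathbf{T}$ acts on it through a character $\chi$. Comparing the terms of degree $n$ in $b$, we get
$$R_{|H} \circ g = \chi(g)^{-n}R_{|H} \quad \text{for all } g \in \mathbf{T}.$$
The polynomial $R_{|H}$ is divisible by $a$, because $n \ge 3$. It has no other linear factor, because its quadratic factor has rank at least $22$. Thus $\mathbf{T}$ preserves $V_\bC$. It then preserves the orthogonal line $\bC\lambda$, and it fixes $\lambda$ by connectedness.

It follows that $g^{-1}ug = \chi(g)^{-n}u$ on $V_\bC$. Taking determinants shows that $\chi$ has finite order, so $\chi = 1$. Therefore $\mathbf{T}$ commutes with $u$, and it acts on each $V_{i,\bC}$ through $\SO(V_{i,\bC})$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
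We have seen that $M$ and $X$ are simple. Suppose that $Y$ is a projective manifold such that $H^\bullet(Y,\bR) \simeq H^\bullet(X,\bR)$ as graded algebras. Then $\dim Y = 2n$. We identify $H^2(Y,\bR)$ with $H^2(X,\bR)$, so that $\int_Y x^{2n} = \kappa\,\Phi(x)$ for some $\kappa \in \bR^*$. This space now has a second rational structure, namely $H^2(Y,\bQ)$. We call an object \emph{$Y$-rational} if it is defined over $\bQ$ for this structure. In the rest of the proof, Hodge types refer to $Y$.

\medskip
\emph{Step 1. The subspaces $V_\bR$ and $W := \bR\lambda \oplus \bR e$ and the endomorphism $u$ are $Y$-rational.}

The Lie algebra of the stabilizer of the $Y$-rational polynomial $\kappa\Phi$ is $Y$-rational. By Lemma~\ref{lem-group}, the images of its elements span $V_\bR$, and their common kernel is $W$. So these two subspaces are $Y$-rational. Put $V_Y := V_\bR \cap H^2(Y,\bQ)$.

Choose $y_1 \in V_Y$ with $q(y_1) \ne 0$, and let $q' := q/q(y_1)$ on $V_\bR$. By~\eqref{eq-form}, the polynomial $q'^n$ is $Y$-rational. A conjugate of $q'$ under $\mathrm{Aut}(\bC)$ thus differs from $q'$ by a root of unity, and it takes the value $1$ at $y_1$. Hence $q'$ is $Y$-rational.

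Next choose a $Y$-rational point $a\lambda + be$ of $W$ with $b^ng_1(a,b) \ne 0$. The quadratic part of $y \mapsto \kappa\,\Phi(y + a\lambda + be)$ is $Y$-rational. By~\eqref{eq-form} it has the form $q'(y,(\alpha + \beta u)y)$, where $\alpha,\beta \in \bR$ and $\beta \ne 0$. So $\alpha + \beta u$ is $Y$-rational. Its trace-free part $\beta u_0$ is then $Y$-rational too, where
$$u_0 := u - \tfrac{1}{22}\mathrm{tr}(u) \in K.$$
The eigenvalues of $u_0$ are real and not all zero, so $\mathrm{tr}(u_0^2)$ is a positive rational number. As $\beta^2\,\mathrm{tr}(u_0^2) \in \bQ$, we get $\beta^2 \in \bQ$. Thus $u_0^2$ is $Y$-rational.

The element $u_0$ has degree $11$ over $\bQ$, so $u_0^2 \notin \bQ$. Since $11$ is prime, $\bQ[u_0^2] = K$. Hence $u$ is $Y$-rational, and $V_Y$ is a vector space over $K$.

\medskip
\emph{Step 2. We have $H^{2,0}(Y) \ne 0$.}

Let $\omega = y_0 + a\lambda + be$ be an ample class on $Y$, with $y_0 \in V_\bR$. Put
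$$I(x) := \int_Y x^2\omega^{2n-2}.$$
Up to a positive constant, $I(x)$ is the coefficient of $\varepsilon^2$ in $\kappa\,\Phi(\omega + \varepsilon x)$. By~\eqref{eq-form}, there are real numbers $\alpha'$ and $\beta'$ such that
\begin{equation}\label{eq-hess}
I(y) = q\big(y,(\alpha' + \beta' u)y\big) \quad \text{for all } y \in V_\bR \text{ with } q(y,y_0) = 0.
\end{equation}

We claim that the right-hand side of~\eqref{eq-hess} is non-negative on a three-dimensional subspace of $V_\bR$. Let $\mu$ be the eigenvalue of $u$ on the positive plane $P$. If $\alpha' + \beta'\mu \ge 0$, the form is non-negative on $P$. Suppose that $\alpha' + \beta'\mu < 0$. By the last assertion of Proposition~\ref{pro-isom}.iii), the operator $\alpha' + \beta' u$ is then a negative scalar on one of the negative definite planes, and the form is positive on that plane. In both cases, adding an isotropic line of $\Pi$ proves the claim.

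Intersecting with the orthogonal complement of $y_0$, we find a plane in $H^2(Y,\bR)$ on which $I \ge 0$. By the Hodge index theorem, $I$ is negative definite on a hyperplane of $H^{1,1}(Y,\bR)$. Therefore $H^{1,1}(Y,\bR) \ne H^2(Y,\bR)$.

\medskip
\emph{Step 3. The space $V_Y$ contains no non-zero Hodge class.}

Let the unit circle act on $H^{p,q}(Y) \subset H^2(Y,\bC)$ by $z^{p-q}$. This action is real and preserves $\Phi$. By Lemma~\ref{lem-group}, it is trivial on $W$, and it acts on each $V_i$ through $\SO(V_i)$.

Suppose that it fixes a non-zero $y \in V_Y$. Then it fixes every vector of $Ky \otimes_\bQ \bR$. This space is isomorphic to $K \otimes_\bQ \bR$ as a module over $\bR[u]$, so it contains a non-zero vector of each $V_i$. An element of $\SO(V_i)$ which fixes a non-zero vector is the identity. So the circle acts trivially on $H^2(Y,\bC)$, contrary to Step 2.

\medskip
\emph{Step 4. Conclusion.}

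The decomposition $H^2(Y,\bR) = V_\bR \oplus W$ is $Y$-rational and is preserved by the circle. The component $y_0$ of the ample class $\omega$ is thus a Hodge class in $V_Y$, and $y_0 = 0$ by Step 3. Since~\eqref{eq-form} has no term linear in $y$, every class in $V_\bR$ is primitive with respect to $\omega$.

The identity component of $\SO(\Pi)$ is isomorphic to $\bR$. Hence the circle acts trivially on $\Pi$, that is, $\Pi \subset H^{1,1}(Y,\bR)$. Let $y \in \Pi$ be a non-zero isotropic vector. By~\eqref{eq-hess} we have $I(y) = 0$. But $y$ is a non-zero real primitive class of type $(1,1)$, so $I(y) < 0$ by the Hodge index theorem. This contradiction shows that $Y$ does not exist.

The last assertion of the theorem follows, since homotopy equivalences and deformations preserve the real cohomology algebra.
\end{proof}

It remains to treat odd dimensions. By a good minimal model of $X$ we mean a normal compact K\"ahler variety $X'$ bimeromorphic to $X$, with terminal singularities and semi-ample canonical divisor.

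\begin{proof}[Proof of Proposition~\ref{pro-odd}]
Let $X'$ be a good minimal model of $X$. A simple manifold has no non-constant meromorphic function, so $K_{X'}$ is torsion. By~\cite[Theorem A]{BGL}, some finite quasi-\'etale cover of $X'$ is a product of a torus, irreducible Calabi--Yau varieties, and irreducible symplectic varieties. This cover is simple, so it has only one factor of positive dimension.

This factor is not symplectic, because its dimension is odd. It is not an irreducible Calabi--Yau variety either: such a variety of dimension at least $3$ has no non-zero reflexive $2$-form, so a K\"ahler resolution would be projective. The cover is therefore a simple torus. It has no proper subvariety of positive dimension, since the translates of such a subvariety would cover it. Hence every proper closed analytic subset of $X'$ is finite.

By~\cite[Theorem B]{BGL}, the variety $X'$ has a locally trivial algebraic approximation. After shrinking the base, this deformation is trivial in a neighborhood of any given finite subset of $X'$. We now use Lin's lifting criterion (\cite[Corollary 2.4]{Lin01}; see also~\cite[Proposition 1.7]{Lin3}). It states that $X$ has an algebraic approximation provided that, for each closed analytic subset of $X'$ of codimension at least $2$, some algebraic approximation of $X'$ is trivial near that subset. This condition holds here, so $X$ has an algebraic approximation.
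\end{proof}

\end{document}
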